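\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\title[K\"ahler manifolds with a pole]{A uniformization theorem for K\"ahler manifolds with a pole}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be an $n$-dimensional K\"ahler manifold with a pole whose radial curvature lies between $-K(r)$ and $k(r)$, where $\int_0^\infty sK(s)\,ds<\infty$ and $\int_0^\infty sk(s)\,ds\le 1$. We prove that $M$ is biholomorphic to $\C^n$, as conjectured by R.~E.~Greene and H.~Wu. No other curvature is assumed to be bounded. The proof uses $L^2$ estimates for $(n,1)$-forms to give the tangent cone at infinity a complex structure, and then identifies this cone through the contact structure of its link.
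\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the characterization of $\C^n$ by curvature. A point $o$ of a Riemannian manifold $M$ is a \emph{pole} if $\exp_o:T_oM\to M$ is a diffeomorphism. We write $r$ for the distance from $o$. The \emph{radial curvatures} are the sectional curvatures of the planes which contain $\nabla r$.

A simply connected complete surface whose curvature decays fast enough is conformally equivalent to $\C$. In higher dimension, Siu and Yau \cite{SY} proved that a simply connected complete K\"ahler manifold with sectional curvature between $-Ar^{-2-\epsilon}$ and $0$ is biholomorphic to $\C^n$. Greene and Wu \cite{GW} developed function theory on manifolds with a pole under the following much weaker condition: there are continuous functions $k,K\ge0$ such that
\begin{equation}\label{GW}
\begin{gathered}
-K(r)\le \text{radial curvature}\le k(r),\\
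\int_0^\infty sK(s)\,ds<\infty,\qquad \int_0^\infty sk(s)\,ds\le1 .
\end{gathered}
\end{equation}
They showed that $\exp_o$ is then a quasi-isometry, and conjectured that a K\"ahler manifold with a pole which satisfies \eqref{GW} is biholomorphic to $\C^n$. Partial results are due to Mok--Siu--Yau \cite{MSY} and Kasue--Ochiai \cite{KO}. The closest one that we know is the following theorem of K.~Sugiyama \cite{Su}.

\begin{theorem}\label{old}
Let $M$ be a K\"ahler manifold of dimension $n\ge2$ with a pole, satisfying \eqref{GW} with smooth $k$ and $K$. Suppose that $|\mathrm{Ric}|\le H(r)$ for a smooth function $H$ with $\int_0^\infty sH(s)\,ds<\infty$. There is $\gamma_0>0$, depending on $K$, such that $M$ is biholomorphic to $\C^n$ if $\int_0^\infty sk(s)\,ds<\gamma_0$.
\end{theorem}

A bound for the Ricci curvature is what one needs to solve the $\bar\partial$-equation for functions. It is a serious restriction, because a K\"ahler cone has zero radial curvature while its Ricci curvature is usually of exact order $r^{-2}$. Under \eqref{GW} alone, one controls the rescalings of $M$ only in the $C^0$ topology, and their limit need not be flat.

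We work directly with this $C^0$ limit, and solve the $\bar\partial$-equation only for $(n,0)$-forms, where no curvature term occurs. This removes both additional hypotheses of Theorem \ref{old} and proves the conjecture.

\begin{theorem}\label{main}
Let $M$ be a K\"ahler manifold of dimension $n$ with a pole. If the radial curvature of $M$ satisfies \eqref{GW}, then $M$ is biholomorphic to $\C^n$.
\end{theorem}

Curvature is used only in Lemma \ref{hess}, so the proof also gives the next statement.

\begin{corollary}
Let $(M,g)$ be a K\"ahler manifold of dimension $n$ with a pole. Suppose that $r^2$ is strictly plurisubharmonic and that $|\Hess(r^2/2)-g|\le\eta(r)$, where $\eta(s)\to0$ as $s\to\infty$ and $\int_1^\infty\eta(s)\,ds/s<\infty$. Then $M$ is biholomorphic to $\C^n$.
\end{corollary}

In Section 3 we show that the tangent cone of $M$ at infinity is a complex manifold away from its vertex. In Section 4 we show that its link is the standard contact sphere. By McLean \cite{Mc}, the vertex then has the minimal discrepancy of a smooth point. This is known to imply smoothness for $n\le3$, and a conjecture of Shokurov predicts it in general. Li and Zhou \cite{LZ1,LZ2} met the same question for asymptotically conical metrics on $\C^n$. We prove the case that we need in Section 5, starting from their work on orbifold rational curves. In Section 6 we pass from the cone back to $M$.

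\section{Preliminaries}

This section fixes the notation and lists the main theorems that we quote. Let $(M,g,J)$ be as in Theorem \ref{main}.

\begin{lemma}\label{hess}
The function $r^2$ is strictly convex, hence strictly plurisubharmonic. Moreover $|\Hess(r^2/2)-g|\le\eta(r)$ in operator norm, where $\eta(s)\to0$ as $s\to\infty$ and $\int_1^\infty\eta(s)\,ds/s<\infty$.
\end{lemma}

\begin{proof}
The argument is that of \cite{GW}. Let $f''=-kf$ and $F''=KF$, with value $0$ and derivative $1$ at $0$. As long as $f>0$ we have $f(s)\le s$ and $f'(s)=1-\int_0^skf\ge0$, so $f>0$ on $(0,\infty)$. Since $f(s)<s$ whenever $s>0$ and $k(s)>0$, the derivative $f'$ decreases to a positive limit. Since $F\le sF'$, we have $(\log F')'\le sK$, and $F'$ increases to a finite limit. By the Hessian comparison theorem, the eigenvalues of $\Hess(r^2/2)$ lie between $rf'/f\in(0,1]$ and $rF'/F\ge1$. Take $\eta(s)=s(\log(F/f))'$.
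\end{proof}

We identify $M$ with $\R^{2n}$ by $\exp_o$, so that $r(x)=|x|$, and write $B(x,s)$ for Euclidean balls. The dilations $R_t(x)=e^tx$ are the flow of $Z=\nabla(r^2/2)$. Put
\[
g_t=e^{-2t}R_t^*g,\qquad J_t=R_t^*J .
\]
With $S=\nabla Z-I$ we have $L_Zg-2g=2g(S\cdot,\cdot)$. Since $\nabla J=0$, we also have $L_ZJ=JS-SJ$. Thus $\partial_tg_t$ and $\partial_tJ_t$ have $g_t$-norm at most $2\eta(e^tr)$. By Lemma \ref{hess}, $(g_t,J_t)$ converges locally uniformly on $\R^{2n}\setminus\{0\}$ to a continuous almost Hermitian structure $(g_\infty,J_\infty)$, and
\begin{equation}\label{limit}
R_t^*g_\infty=e^{2t}g_\infty,\qquad R_t^*J_\infty=J_\infty,\qquad dr(J_\infty Z)=0 .
\end{equation}
The Levi form of $r^2$ with respect to $J_t$ converges locally uniformly to $g_\infty$.

In particular $g$ is uniformly equivalent to the Euclidean metric. For $n=1$, $M$ is therefore quasiconformally equivalent to $\C$, and so biholomorphic to $\C$. From now on we assume $n\ge2$.

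We use the following five results.

\smallskip
\noindent(A) \emph{The $L^2$ estimate} \cite[Chapter VIII]{De}. Let $\varphi$ be a smooth strictly plurisubharmonic function on a Stein $n$-manifold, and use the metric $\ddb\varphi$. For each $\bar\partial$-closed $(n,1)$-form $f$ with $\int|f|^2e^{-\varphi}dV<\infty$ there is an $(n,0)$-form $u$ with $\bar\partial u=f$ and
\[
\int|u|^2e^{-\varphi}dV\le\int|f|^2e^{-\varphi}dV .
\]
Here $|u|^2dV$ does not depend on the metric, and $|f|^2dV$ decreases when the metric increases.

\smallskip
By a \emph{cone} we mean a normal affine variety $V\subset\C^N$ of dimension $n$ such that $V^*=V\setminus\{0\}$ is smooth and $V$ is invariant under an action $\lambda\cdot x=(\lambda^{a_1}x_1,\dots,\lambda^{a_N}x_N)$ of $\C^*$ with positive integer weights. We take the action to be effective on $V$. The \emph{link} of $V$ is its intersection with a small sphere about $0$, with the contact structure given by the complex tangent spaces.

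\smallskip
\noindent(B) \emph{K\"ahler cones} \cite[Section 3]{vC}. A K\"ahler cone over a compact Sasakian manifold is biholomorphic to $V^*$ for a cone $V$. The embedding can be chosen so that the torus generated by the Reeb field acts diagonally.

\smallskip
\noindent(C) \emph{McLean's theorem} \cite[Theorem 1.1]{Mc}. If the link of a normal isolated $\Q$-Gorenstein singularity of dimension $n$ is contactomorphic to the standard sphere, then its minimal discrepancy is $n-1$. So every divisor over the point has log discrepancy at least $n$.

\smallskip
\noindent(D) \emph{Orbifold rational curves} \cite[Section 2]{LZ2}; see also \cite{ChT}. If a cone $V$ is log terminal, then the Fano orbifold $[V^*/\C^*]$ receives a nonconstant morphism from some weighted projective line $\PP(1,\ell)$. Removing the orbifold point and lifting, we obtain a nonconstant polynomial map $\C\to V^*$.

\smallskip
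\noindent(E) \emph{Basins of attraction.} Let $G_j$ be injective holomorphic self-maps of the unit ball of $\C^n$ with $a|z|\le|G_j(z)|\le b|z|$, where $0<a<b<1$ do not depend on $j$. Then the direct limit of the balls under the maps $G_j$ is biholomorphic to $\C^n$. Indeed, by Forn\ae ss and Stens\o nes \cite{FS} it is the basin of a uniformly attracting sequence of automorphisms of $\C^n$, and by Bera and Verma \cite{BV} such a basin is biholomorphic to $\C^n$.

\section{Holomorphic coordinates for $C^0$ limits of complex structures}

The tensor $J_\infty$ is only continuous, so Newlander--Nirenberg theorems for rough structures such as \cite{HT} do not apply to it. We construct coordinates for $J_t$ with bounds independent of $t$ instead.

\begin{lemma}\label{compact}
Let $J_j$ be smooth complex structures on an open subset of $\R^{2n}$ which converge locally uniformly to $J'$. Every locally bounded sequence of $J_j$-holomorphic functions $h_j$ has a subsequence which converges locally uniformly and in $W^{1,4n}_{\mathrm{loc}}$. The limit satisfies $dh\circ J'=i\,dh$ almost everywhere.
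\end{lemma}

\begin{proof}
On a small ball the $J_j$ are close to a constant structure. In linear coordinates for it, $\bar\partial h_j=\mu_j\partial h_j$, where the matrices $\mu_j$ are small and converge uniformly. The Calder\'on--Zygmund inequality gives $\|dv\|_{4n}\le C\|\bar\partial v\|_{4n}$ for $v$ with compact support. Applied to $\chi h_j$ with a cutoff $\chi$, it bounds $h_j$ in $W^{1,4n}_{\mathrm{loc}}$, and hence in a H\"older space. So a subsequence converges locally uniformly. The same inequality for $\chi(h_j-h_{j'})$ gives convergence in $W^{1,4n}_{\mathrm{loc}}$.
\end{proof}

Let $W_j$ and $W$ be complex manifolds with the same underlying topological space. We write $W_j\to W$ if every point has a neighborhood with embeddings $w_j$ and $w$ into $\C^n$, holomorphic for $W_j$ and $W$ respectively, such that $w_j\to w$ uniformly. The smooth structures need not agree.

\begin{lemma}\label{glue}
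Suppose that $W_j\to W$, and let $L\subset W$ be compact. For large $j$ there are smooth embeddings $\Phi_j$ of a neighborhood of $L$ into $W_j$ with the following properties. We have $\Phi_j\to\id$ uniformly, and the pulled back complex structures converge in $C^\infty$ to that of $W$. If $W_j$-holomorphic functions $h_j$ converge locally uniformly to $h$, then $h$ is $W$-holomorphic and $h_j\circ\Phi_j\to h$ in $C^\infty_{\mathrm{loc}}$.
\end{lemma}

\begin{proof}
Cover a neighborhood of $L$ by finitely many charts $w_\alpha$, $w_{j\alpha}$ as above. By degree theory, the image of $w_{j\alpha}$ contains any given compact subset of the image of $w_\alpha$ for large $j$. On slightly smaller sets, $\phi_{j\alpha}=w_\alpha^{-1}\circ w_{j\alpha}$ is a holomorphic embedding from $W_j$ to $W$ which tends to the identity. The maps $\phi_{j\alpha}\circ\phi_{j\beta}^{-1}$ are holomorphic, so they tend to the identity in $C^\infty_{\mathrm{loc}}$.

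Embed $W$ smoothly in a Euclidean space, with tubular retraction $\pi$. For a partition of unity $\chi_\alpha$, put
\[
\Psi_j=\pi\bigg(\frac{\sum_\alpha(\chi_\alpha\circ\phi_{j\alpha})\,\phi_{j\alpha}}{\sum_\alpha\chi_\alpha\circ\phi_{j\alpha}}\bigg).
\]
Then $\Psi_j\circ\phi_{j\beta}^{-1}\to\id$ in $C^\infty_{\mathrm{loc}}$ for each $\beta$. Thus $\Psi_j$ is an embedding on sets of a fixed small size. Being uniformly close to the identity, it is an embedding near $L$. Take $\Phi_j=\Psi_j^{-1}$. The last assertion follows from Cauchy's estimates for $h_j\circ\phi_{j\beta}^{-1}$.
\end{proof}

In the next lemma we obtain functions as quotients of holomorphic $n$-forms, following Siu and Yau \cite{SY}. The norm $|z|$ may come from any real inner product on $\C^n$.

\begin{lemma}\label{fill}
Let $X_j$ be complex $n$-manifolds, each with a smooth strictly plurisubharmonic function. Let $\Theta_j:\{c_j<|z|<3\}\to X_j$ be smooth open embeddings with $c_j\to0$, such that the pulled back complex structures converge in $C^\infty_{\mathrm{loc}}$ to the standard one. Suppose that $\tau_j=|\Theta_j^{-1}|$, extended by the constant $c_j$, is a continuous proper map $X_j\to[c_j,3)$. Then for large $j$ there are holomorphic embeddings $F_j:\{\tau_j<2\}\to\C^n$, whose images contain $\{|z|\le3/2\}$, such that $F_j\circ\Theta_j\to\id$ in $C^\infty_{\mathrm{loc}}$ on $\{0<|z|<2\}$.
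\end{lemma}

\begin{proof}
We suppress $\Theta_j$ from the notation. For large $j$ the domain $\{\tau_j<5/2\}$ is strictly pseudoconvex and has a strictly plurisubharmonic function, so it is Stein.

Fix a small $c>0$. Let $\chi$ vanish for $\tau_j\le c$ and equal $1$ for $\tau_j\ge2c$, with $|d\chi|\le C/c$. Put $z_0=1$. For $0\le i\le n$, let $\alpha_i$ be the $(n,0)$-part on $X_j$ of $\chi z_i\,dz$, where $dz=dz_1\wedge\dots\wedge dz_n$. Let $\varphi$ be a regularized maximum of $\tau_j^2$ and $c^2/4$ which equals $\tau_j^2$ for $\tau_j\ge c$, plus a small multiple of the given strictly plurisubharmonic function. For large $j$, $\varphi$ is strictly plurisubharmonic, $|\varphi|\le10$, and $\ddb\varphi$ is bounded below on $\{\tau_j\ge c\}$ independently of $c$ and $j$.

As $j\to\infty$, $\bar\partial\alpha_i$ tends uniformly to $z_i\bar\partial\chi\wedge dz$. By (A) we can solve $\bar\partial u_i=\bar\partial\alpha_i$ with
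\[
\limsup_{j\to\infty}\int|u_i|^2dV\le Cc^{2n-2}.
\]
Since $n\ge2$, letting $c\to0$ slowly gives holomorphic $n$-forms $\sigma_{ji}=\alpha_i-u_i$ which converge to $z_i\,dz$ in $L^2_{\mathrm{loc}}$ on $\{0<|z|<5/2\}$. By interior elliptic estimates they converge in $C^\infty_{\mathrm{loc}}$.

For large $j$ the form $\sigma_{j0}$ has no zero near $\{\tau_j=2\}$. A Stein manifold of dimension at least two contains no compact hypersurface, so $\sigma_{j0}$ has no zero on $\{\tau_j\le2\}$. Put $F_j=(\sigma_{j1}/\sigma_{j0},\dots,\sigma_{jn}/\sigma_{j0})$. For the same reason its Jacobian has no zero there. The restriction of $F_j$ to $\{\tau_j=2\}$ is an embedding close to the inclusion of the sphere. By degree theory, a point inside this embedded sphere has one preimage and a point outside has none. As $F_j$ is open, it is injective on $\{\tau_j<2\}$.
\end{proof}

The following proposition is proved by induction on scales, in the manner of Reifenberg's and Campanato's regularity arguments.

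\begin{proposition}\label{charts}
Let $J^0$ be a constant complex structure on $\R^{2n}$ and let $\delta>0$. There is $\epsilon>0$ with the following property. If $J'$ is a smooth integrable structure on $B(x,4s)$ with $|J'-J^0|\le\epsilon$, then there is a holomorphic embedding
\[
w:(B(x,s),J')\to(\R^{2n},J^0)\quad\text{with}\quad|w-\id|\le\delta s .
\]
\end{proposition}

\begin{proof}
We may assume that $\delta$ is small. Call such a map $w$ a chart of size $s$ at $x$. We claim that for small $\epsilon$ the following holds: if $|J'-J^0|\le\epsilon$ on $B(0,4)$ and every point of $B(0,7/2)$ has a chart of size $1/10$, then $0$ has a chart of size $1$.

Suppose that this fails for a sequence $J_j\to J^0$. By Lemma \ref{compact}, the charts at a point $y$ subconverge to a $J^0$-holomorphic map within $\delta/10$ of the identity. By Cauchy's estimates, this map is an embedding on $B(y,1/20)$. Composing with its inverse, we get $J_j$-holomorphic embeddings near $y$ which tend to the identity. After passing to a subsequence, Lemma \ref{glue} therefore gives embeddings $\Phi_j\to\id$ of $\overline{B(0,3)}$ with $\Phi_j^*J_j\to J^0$ in $C^\infty$. Apply Lemma \ref{fill} to $X_j=(B(0,3),\Phi_j^*J_j)$. By the maximum principle, $F_j\to\id$ uniformly near $0$ as well. Hence $F_j\circ\Phi_j^{-1}$ is a chart of size $1$ for large $j$. This proves the claim.

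Now normalize $x=0$ and $s=1$. If there were no chart, the claim and its rescalings would give points $y_m\in\overline{B(0,35/9)}$ without a chart of size $10^{-m}$. But by the Newlander--Nirenberg theorem, each $y$ has holomorphic coordinates $w$ with $w(y)=y$ and
\[
dw(y)=\tfrac12\big(I-J^0J'(y)\big)=I+O(\epsilon),
\]
locally uniformly in $y$. If $\epsilon$ is small compared with $\delta$, these give charts of all sufficiently small sizes on a compact set. This is a contradiction.
\end{proof}

By compactness, $\epsilon$ can be chosen uniformly when $J^0$ varies in a compact set. Let $W_t$ be $\R^{2n}\setminus\{0\}$ with the structure $J_t$.

\begin{proposition}\label{W}
The topological space $\R^{2n}\setminus\{0\}$ has a structure $W$ of complex manifold such that $W_t\to W$ as $t\to\infty$. The maps $R_t$ are the flow of a real holomorphic vector field $\xi$ on $W$, and $r$ is constant along the flow of $J\xi$.
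\end{proposition}

\begin{proof}
Fix $x\neq0$ and a small $\delta$. For small $s$ and large $t$, Proposition \ref{charts} applies to $J_t$ on $B(x,4s)$ with $J^0=J_\infty(x)$. Let $w_t$ be the resulting chart.

We first show that the $w_t$ are uniformly injective on $B(x,s/8)$. Let $y\ne y'$ lie in this ball, and put $s_m=2^{-m}s$. Let $w^0=w_t$, and for $m\ge1$ let $w^m$ be a chart of size $s_m$ at $y$. The holomorphic map $w^{m-1}\circ(w^m)^{-1}$ is within $3\delta s_m$ of the identity on $B(y,3s_m/4)$. So its derivative is within $1/2$ of $I$ on $B(y,s_m/2)$, and
\[
|w^{m-1}(y)-w^{m-1}(y')|\ge\tfrac12|w^m(y)-w^m(y')|\quad\text{if }|y-y'|\le s_m/4 .
\]
For the last $m$ with $|y-y'|\le s_m/4$ we have $|w^m(y)-w^m(y')|\ge s_m/16$. It follows that $|w_t(y)-w_t(y')|\ge|y-y'|^2/s$. By Lemma \ref{compact}, every sequence $t_j\to\infty$ has a subsequence along which $w_t$ converges to a topological embedding $w$ of $B(x,s/8)$ of class $W^{1,4n}$.

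Let $h\in W^{1,4n}_{\mathrm{loc}}$ be continuous, and let $\theta$ be a smooth $(2n-1)$-form with compact support in the domain of $h\circ w^{-1}$. Approximating $w$ by smooth maps in $W^{1,4n}$, and using the degree formula and Stokes' theorem, we get
\begin{equation}\label{parts}
\int(h\circ w^{-1})\,d\theta=\pm\int dh\wedge w^*\theta .
\end{equation}
Suppose that $dh\circ J_\infty=i\,dh$ and that $\theta$ has type $(n,n-1)$. Then $dh\wedge w^*\theta$ contains $n+1$ factors of type $(1,0)$ and vanishes. So $h\circ w^{-1}$ is holomorphic. The converse follows from the chain rule.

Hence all the limits $w$ form a holomorphic atlas. Its holomorphic functions are the $W^{1,4n}_{\mathrm{loc}}$ solutions of $dh\circ J_\infty=i\,dh$. This defines $W$. Two subsequential limits differ by a biholomorphism, so $W_t\to W$ without passing to a subsequence.

By \eqref{limit}, $R_t$ is a continuous one-parameter group of automorphisms of $W$. It is therefore generated by a real holomorphic vector field $\xi$. In a chart, $dw(Z)=\xi$ and $dw(J_\infty Z)=J\xi$ almost everywhere. Take $\theta=\iota_{J\xi}\Omega$, where $\Omega$ is any test form of top degree. Then $dr\wedge w^*\theta=dr(J_\infty Z)\,w^*\Omega=0$. By \eqref{parts}, $(J\xi)r=0$ in the sense of distributions on $W$. Since $r$ is continuous, it is constant along the flow.
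\end{proof}

\section{The contact structure at infinity}

The function $r^2$ need not be smooth on $W$. We replace it by a smooth function without changing the contact type of its level sets.

\begin{proposition}\label{link}
There is a smooth strictly plurisubharmonic function $\psi>0$ on $W$ such that $\psi\circ R_t=e^{2t}\psi$ and $\{\psi=1\}$ is contactomorphic to the standard sphere.
\end{proposition}

Write $W_\infty=W$ and $q_x(v)=g_\infty(x)(v,v)$. The pairs $(q_x,J_\infty(x))$ form a compact set, and in this section $C$ denotes constants which depend only on that set. We fix $\delta>0$, small in terms of these constants. For $t\le\infty$, a \emph{chart of scale $s$ at $x$} is a $W_t$-holomorphic embedding
\[
w:B(x,s|x|)\to(\R^{2n},J_\infty(x))\quad\text{with}\quad|w-\id|\le\delta s|x| .
\]

\begin{lemma}\label{peak}
There are $s_0\in(0,\delta]$ and $t_0$ with the following property. Let $s\le s_0$, $t_0\le t\le\infty$ and $1/4\le|x|\le4$. Then $W_t$ has a chart of scale $s$ at $x$, and a pluriharmonic function $h$ on $B(x,s|x|)$ with
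\[
|r^2-h-q_x(\cdot-x)|\le\delta s^2|x|^2 .
\]
For $t=\infty$ this holds at every $x\ne0$.
\end{lemma}

\begin{proof}
First let $t<\infty$. The charts are given by Proposition \ref{charts}. Suppose that $h$ does not exist for sequences $s_j\to0$, $t_j\to\infty$ and $x_j\to x$. Rescale $B(x_j,s_j|x_j|)$ to the unit ball, and divide $g_{t_j}$ and $r^2$ by $s_j^2|x_j|^2$. We obtain K\"ahler structures which converge locally uniformly to the constant structure $(q,J^0)=(q_x,J_\infty(x))$. We also obtain functions $\varphi_j$ such that $\beta_j=\ddb\varphi_j$ converges locally uniformly to $\ddb q$.

By Proposition \ref{charts} and Lemma \ref{compact}, there are holomorphic embeddings $w_j$ of $B(0,4)$ into $(\R^{2n},J^0)$ which tend to the identity uniformly and in $W^{1,4n}_{\mathrm{loc}}$. So the closed positive $(1,1)$-forms $(w_j)_*\beta_j$ converge weakly to $\ddb q$ on $B(0,3)$. They have locally bounded mass, and hence have plurisubharmonic potentials $u_j$ which are bounded in $L^1(B(0,2))$. We may assume that $u_j\to u$ in $L^1_{\mathrm{loc}}$. Then $u-q$ is pluriharmonic.

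The functions $v_j=u_j\circ w_j$ are locally bounded above, and their suprema on a fixed ball are bounded below. Since the metrics are K\"ahler, the Laplace--Beltrami operator applied to $v_j$ is a constant multiple of the trace of $\beta_j$, which is bounded. By the Harnack and H\"older estimates for equations in divergence form \cite[Chapter 8]{GT}, the $v_j$ are locally bounded and equicontinuous. Thus $v_j\to u$ locally uniformly. Now
\[
h_j=\varphi_j-v_j+(u-q)\circ w_j
\]
is pluriharmonic, and $\varphi_j-h_j\to q$ uniformly on $B(0,1)$. This is a contradiction.

For $t=\infty$ we take limits. A limit of charts has an image with interior points, being close to the identity, so it is an embedding by Hurwitz's theorem. The last assertion follows by dilation.
\end{proof}

With $w$ and $h$ as in Lemma \ref{peak}, we call
\[
b=h+\tfrac12q_x(w-x)
\]
a \emph{block of scale $s$ at $x$}, and we call $B(x,s|x|/2)$ its \emph{core}. A block is smooth and strictly plurisubharmonic, and
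\begin{equation}\label{block}
\big|b-r^2+\tfrac12q_x(\cdot-x)\big|\le C\delta s^2|x|^2 .
\end{equation}
We say that a smooth function $f$ is \emph{$s$-radial at $y$} if, for every chart $w$ of scale $s$ at $y$, the derivative of $f\circ w^{-1}$ at $w(y)$ in the direction of the vector $y$ is positive. This is a convex condition on $df(y)$, and it implies $df(y)\ne0$.

\begin{lemma}\label{radial}
A block of scale $s$ or $2s$ is $s$-radial at every point of its core. For fixed finite $t\ge t_0$, the function $r^2$ is $s$-radial on $\{1/2\le r\le2\}$ when $s$ is small enough.
\end{lemma}

\begin{proof}
Let $y$ lie in the core of $b=h+\frac12q_x(w-x)$, and let $w'$ be a chart of scale $s$ at $y$. On $B(y,s|y|/4)$, the pluriharmonic function $h\circ w'^{-1}$ differs from the affine function $|y|^2+2\langle y,\cdot-y\rangle$ by at most $C(\delta s+s^2)|y|^2$. By the gradient estimate for harmonic functions, its derivative at $w'(y)$ in the direction $y$ is at least $(2-C\delta-Cs)|y|^2$. The holomorphic map $w\circ w'^{-1}-x$ is bounded by $Cs|y|$ on that ball, so the second term of $b$ contributes at most $Cs|y|^2$. Since $s\le\delta$, the total is positive.

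For the second assertion, rescale charts of scale $s$ to the unit ball and let $s\to0$. The rescalings of $J_t$ converge smoothly to constant structures. So the charts subconverge smoothly to maps which are harmonic for a constant metric and within $\delta$ of the identity. Hence $|dw(y)-I|\le C\delta$ for small $s$, which gives the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{link}]
We patch the blocks by Richberg's method \cite{Ri}. For $s\le s_0$, choose a locally finite $R_1$-invariant set of centers $x$ such that the balls $B(x,\delta s|x|)$ cover $\R^{2n}\setminus\{0\}$. Choose a block at each center; for finite $t$ we use only the centers with $1/4\le|x|\le4$. Let $\psi_{s,t}$ be the regularized maximum of the blocks \cite[Lemma I.5.18]{De}, with smoothing parameter $\delta s^2|x|^2$ for the block at $x$.

By \eqref{block} and the choice of $\delta$, a block does not contribute outside its core. So $\psi_{s,t}$ is smooth and strictly plurisubharmonic near the shell $L=\{1/2\le r\le2\}$, and on all of $W$ if $t=\infty$. It satisfies $|\psi_{s,t}-r^2|\le C\delta s^2r^2$. Its differential at $y$ is a convex combination of the differentials of blocks whose cores contain $y$. By Lemma \ref{radial}, it is both $s$-radial and $(s/2)$-radial.

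On $W$, the operation $b\mapsto e^{2\tau}b\circ R_{-\tau}$ takes blocks to blocks of the same scale. We choose the blocks invariantly under this operation for $\tau=1$, and put
\[
\psi=\int_0^1e^{2\tau}\,\psi_{s_0,\infty}\circ R_{-\tau}\,d\tau .
\]
This function is smooth, strictly plurisubharmonic, homogeneous and $s_0$-radial, and $|\psi-r^2|\le C\delta s_0^2r^2$.

Let $\Phi_t$ be given by Lemma \ref{glue} for a slightly larger shell, and put $f_t=\psi\circ\Phi_t^{-1}$. For large $t$, $f_t$ is strictly plurisubharmonic on $L\subset W_t$. By Gray's stability theorem, $\{f_t=1\}$ is contactomorphic to $\{\psi=1\}$. Moreover $f_t$ is $s_0$-radial on $L$ for large $t$. Otherwise charts $w_t$ violating the condition would subconverge to a chart $w$ of $W$, with $w_t\circ\Phi_t\to w$ smoothly, and $\psi$ would not be $s_0$-radial.

Fix such a $t$. For large $m$, consider the functions
\[
f_t,\quad\psi_{s_0,t},\quad\psi_{s_0/2,t},\quad\dots,\quad\psi_{2^{-m}s_0,t},\quad r^2
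\]
on $L\subset W_t$. They are strictly plurisubharmonic and within $1/4$ of $r^2$. By Lemma \ref{radial}, any two consecutive ones are $s$-radial for a common $s$, so their convex combinations have no critical points. The level sets at height $1$ thus give an isotopy of compact strictly pseudoconvex hypersurfaces. By Gray's theorem, $\{\psi=1\}$ is contactomorphic to the geodesic sphere of radius $e^t$ in $M$. All geodesic spheres about $o$ are strictly pseudoconvex by Lemma \ref{hess}, and the small ones are standard. A last application of Gray's theorem completes the proof.
\end{proof}

\begin{corollary}\label{iscone}
The manifold $W$ is biholomorphic to $V^*$ for a cone $V$ whose link is the standard contact sphere. The maps $R_t$ act by $x_i\mapsto e^{\alpha_it}x_i$ with $\alpha_i>0$.
\end{corollary}

\begin{proof}
The shell $\{1/2<r<2\}\subset W$ has a bounded strictly plurisubharmonic function. It is therefore Kobayashi hyperbolic \cite{Si}, and its automorphisms form a Lie group which acts properly. The flow of $J\xi$ preserves the compact set $\{r=1\}$, so its closure is a compact torus $T$. The action of $T$ extends to $W$, because it commutes with the dilations.

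Let $\rho$ be the average of $\psi$ over $T$. Then $\xi\rho=2\rho$ and $(J\xi)\rho=0$, so $\ddb\rho$ is a K\"ahler cone metric with Reeb field $J\xi$. Now (B) gives $V$. We have $\alpha_i>0$ since $R_t$ contracts $V$ to its vertex as $t\to-\infty$. Both $\psi$ and $\sum|x_i|^2$ are strictly plurisubharmonic and increase from $0$ to $\infty$ with positive derivative along $\xi$. Convex interpolation and Gray's theorem show that their level sets are contactomorphic.
\end{proof}

\section{Cones whose link is the standard sphere}

\begin{proposition}\label{smooth}
If the link of a cone $V$ is contactomorphic to the standard sphere, then $V$ is smooth.
\end{proposition}

We use a family of rational curves of least degree, as in the characterizations of projective space by Mori \cite{Mo} and Cho--Miyaoka--Shepherd-Barron \cite{CMS}. The comparison between its dimension and the minimal discrepancy (Step 2) is due to Li and Zhou \cite{LZ2}. From the family we produce a vector field of negative weight, in the spirit of Wahl's theorem \cite{Wa}.

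\begin{proof}
The quotient $Y=V^*/\C^*$ is a projective variety with quotient singularities. By the Gysin sequence, $b_1(Y)=0$ and $b_2(Y)=1$. Hence $\operatorname{Pic}(Y)\otimes\Q$ is generated by $\mathcal O_Y(1)$, and every nonzero effective divisor on $Y$ meets every complete curve.

A power of the canonical bundle of $V^*$ descends to $Y$, so this bundle is torsion. It is trivial because $V^*$ is simply connected. A generator $\sigma$ is homogeneous, say of weight $\beta$, since the only units on $V$ are constants. By (C), every divisor over $0$ has log discrepancy at least $n$. In particular $V$ is log terminal.

For a nonconstant polynomial map $u=(u_1,\dots,u_N):\C\to V$, put
\[
\deg u=\max_i\frac{\deg u_i}{a_i}.
\]
If $\deg u=d$, the \emph{leading term} of $u$ is the point $p\in V^*$ whose $i$-th coordinate is the coefficient of $z^{da_i}$ in $u_i$. We call $u$ \emph{good} if it avoids $0$. Good curves exist by (D).

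Let $d=\kappa/\ell$, in lowest terms, be the least degree of a good curve, and let $p$ be the leading term of such a curve. The curves of degree $d$ with leading term $p$ form an affine algebraic set, with the lower coefficients as coordinates. Let $\mathcal M$ be the closure of an irreducible component of the open subset of good curves. It is invariant under translations of $z$ and under the action
\[
(\lambda*u)(z)=\lambda^\kappa\cdot u(\lambda^{-\ell}z)
\]
of $\C^*$. This action has positive weights. Its fixed point is the curve $u^0$ given by $u^0_i=p_iz^{da_i}$.

\smallskip
\emph{Step 1. The map $\mathrm{ev}:\mathcal M\to V$, $u\mapsto u(0)$, is finite.}
By homogeneity it suffices to show that $u\in\mathcal M$ and $u(0)=0$ imply $u=u^0$. Put $d'=\min_i(\operatorname{ord}_0u_i)/a_i$. Then $d'\le d$, with equality only for $u=u^0$.

Write $\|x\|=\max_i|x_i|^{1/a_i}$, and take good curves $u^j\to u$ in $\mathcal M$. Let $z_j$ minimize $\|u^j\|$ on a closed disc about $0$ which contains no other zero of $u$. Then $z_j\to0$ and $c_j=\|u^j(z_j)\|\to0$. Choose $\rho_j>0$ so that the largest modulus of a nonconstant coefficient of
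\[
v^j(z)=c_j^{-1}\cdot u^j(z_j+\rho_jz)
\]
is $1$. Looking at the leading term, we see that $\rho_j\to0$. So a subsequence of $v^j$ converges to a nonconstant curve $v$ with $\|v\|\ge1$ everywhere. Thus $v$ is good.

The function $m_j(\tau)=\log\max_{|z-z_j|=e^\tau}\|u^j(z)\|$ is convex. For fixed $\tau,\tau'$ and large $j$ we therefore have
\[
m_j(\log\rho_j+\tau+1)-m_j(\log\rho_j+\tau)\le m_j(\tau'+1)-m_j(\tau').
\]
Let $j\to\infty$, and then let $\tau\to\infty$ and $\tau'\to-\infty$. We get $\deg v\le d'$. By the minimality of $d$ we have $d'=d$, and so $u=u^0$.

\smallskip
\emph{Step 2. Deformations of a general curve.}
Let $u$ be a general point of $\mathcal M$, and put $\tilde u(\zeta)=\zeta^\kappa\cdot u(\zeta^{-\ell})$. This is a polynomial in $\zeta$ with $\tilde u(0)=p$. It satisfies $\tilde u(\gamma\zeta)=\gamma^\kappa\cdot\tilde u(\zeta)$ for every $\ell$-th root of unity $\gamma$. Thus the good curves of degree $d$ with leading term $p$ are the $\mu_\ell$-equivariant sections, passing through $p$ at $\zeta=0$, of the $V^*$-bundle over $\PP^1$ with transition function $\zeta^\kappa$.

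Let $E$ be the following extension of $u^*TV^*$ to the $z$-sphere. A section $v$ near $z=\infty$ is regular if $\tilde v=(\zeta^\kappa)_*v(\zeta^{-\ell})$ is holomorphic and vanishes at $\zeta=0$. The tangent and obstruction spaces for equivariant sections are the invariant parts of the usual ones, namely $H^0(E)$ and $H^1(E)$. Hence $\dim\mathcal M\ge\chi(E)$.

Let $\gamma^\kappa$ act on $T_pV$ with eigenvalues $\gamma^{\nu_1},\dots,\gamma^{\nu_n}$, where $1\le\nu_i\le\ell$. We let $\nu_1=\ell$ correspond to the direction of the orbit of $p$. In a corresponding equivariant frame $e_i$ along $\tilde u$, a frame of $E$ at $\infty$ is given by $\tilde v_i=\zeta^{\nu_i}e_i$. The value of $\sigma$ on this frame is a unit times $\zeta^{\sum\nu_i-\kappa\beta}$. Therefore $\deg E=\beta d-\sum\nu_i/\ell$, and
\[
\chi(E)=\beta d+\sum_{i=2}^n\Big(1-\frac{\nu_i}{\ell}\Big).
\]

We now recognize this number as a log discrepancy. Let $\mu_m$ be the stabilizer of $p$, so that $\ell$ divides $m$. Let $U$ be a slice to the orbit at $p$, with coordinates $y_2,\dots,y_n$ of $\mu_m$-weights $b_2,\dots,b_n$, so that $\nu_i\equiv\kappa b_i\pmod\ell$. The weighted blow-up of $V$ has the local model
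\[
(\C\times U)/\mu_m\to V,\qquad(\lambda,y)\mapsto\lambda\cdot y,
\]
where $\mu_m$ acts on $\lambda$ with weight $-1$. The form $\sigma$ pulls back to a unit times $\lambda^{\beta-1}d\lambda\wedge dy$. Give $\lambda$ the weight $d$ and $y_i$ the weight $1-\nu_i/\ell$, which is congruent to $-db_i$ modulo $1$. This monomial valuation takes integer values on the invariant monomials. It is therefore a positive integer multiple of the valuation of a divisor over $0$, and its log discrepancy is $\chi(E)$. Hence $\chi(E)\ge n$.

Together with Step 1, this shows that $\dim\mathcal M=n$, that $\mathrm{ev}$ is surjective, and that $\deg E=0$. By generic smoothness, $H^0(E)$ generates the fiber of $E$ at $z=0$. So $E$ has no summand of negative degree, and $E$ is trivial.

\smallskip
\emph{Step 3. The curves are the trajectories of a vector field.}
Put
\[
\Gamma=\{(u(0),u'(0)):u\in\mathcal M,\ u(0)\ne0\}\subset TV^* .
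\]
This is an irreducible variety, finite and surjective over $V^*$. Suppose that its degree $e$ is at least $2$, and let $D_1(x),\dots,D_e(x)$ be its points over a general $x$. Consider the discriminant
\[
Q=\prod_{i\ne j}(D_i-D_j)\in\operatorname{Sym}^{q}TV^*,\qquad q=e(e-1).
\]
It is single-valued and locally bounded, so it is a nonzero holomorphic tensor on $V^*$. The invariance of $\mathcal M$ under $\C^*$ gives $(\lambda^\kappa)_*Q(x)=\lambda^{q\ell}Q(\lambda^\kappa\cdot x)$. For a general $u\in\mathcal M$ we thus have
\[
(\zeta^\kappa)_*Q(u(\zeta^{-\ell}))=\zeta^{q\ell}\,Q(\tilde u(\zeta)).
\]
Since every $\nu_i\le\ell$, this shows that $Q\circ u$ is a holomorphic section of $\operatorname{Sym}^qE$ on the whole sphere, and that it vanishes at $\infty$ if $Q(p)=0$. But $E$ is trivial and $Q(u(0))\ne0$. Hence $Q$ has no zero on $u(\C)\cup\{p\}$.

The image of $u(\C)\cup\{p\}$ in $Y$ is a complete curve, since a nonconstant polynomial map cannot take its values in one $\C^*$-orbit. The branch locus of the normalization of $\Gamma$ over $V^*$ is $\C^*$-invariant and lies in $\{Q=0\}$. By purity it is empty or a divisor. A divisor would descend to $Y$ and meet our curve, so the branch locus is empty. As $V^*$ is simply connected, this contradicts $e\ge2$.

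Thus $\Gamma$ is the graph of a regular vector field $D$ on $V^*$. By normality, $D$ is a derivation of $\C[V]$. By translation invariance, $u'(z)=D(u(z))$ for all good $u\in\mathcal M$. Choose $i$ with $p_i\ne0$, and put $j=da_i$. Differentiating along the curves, we find
\[
D^jx_i\equiv j!\,p_i\ne0 .
\]
So $D$ does not preserve the maximal ideal of $0$. But every derivation preserves the ideal of an isolated singular point \cite{Se}. Hence $0$ is a smooth point.
\end{proof}

\section{Proof of the main Theorem \ref{main}}

It remains to exhaust $M$ by balls whose transition maps are uniform contractions. This way of recognizing $\C^n$ was used by Chau and Tam \cite{CT} in connection with the K\"ahler--Ricci flow.

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{iscone} and Proposition \ref{smooth}, $W=V^*$ for a smooth cone $V$. Any $n$ of the homogeneous coordinates $x_i$ which are local coordinates at $0$ generate $\C[V]$. So we have coordinates $z=(z_1,\dots,z_n)$ which identify $W$ with $\C^n\setminus\{0\}$. In these coordinates $R_{-1}$ is a diagonal matrix $A$ with entries in $(0,1)$. Setting $z(0)=0$, we regard $z$ as a homeomorphism $\R^{2n}\to\C^n$.

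By Proposition \ref{W}, Lemma \ref{glue} and a diagonal argument, there are $c_j\to0$ and smooth embeddings $\Phi_j:\{c_j\le|z|\le3\}\to W_j$ with the following properties. We have $\Phi_j\to\id$ locally uniformly, and $\Phi_j^*J_j$ converges in $C^\infty_{\mathrm{loc}}$ to the standard structure. Let $X_j$ be the bounded component of $\R^{2n}\setminus\Phi_j(\{|z|=3\})$, with the complex structure $J_j$. Since $\Phi_j$ is close to the identity, it maps $\{c_j<|z|<3\}$ onto a collar of the boundary in $X_j$. The function $r^2$ is strictly plurisubharmonic on $X_j$.

So Lemma \ref{fill} applies. It gives $J_j$-holomorphic embeddings $F_j:\Omega_j\to\C^n$, where $\Omega_j$ is the domain bounded by $\Phi_j(\{|z|=2\})$, such that $F_j\to z$ locally uniformly on $\{0<|z|<2\}$. By the maximum principle, the convergence is also uniform near $0$. After small translations we may assume that $F_j(0)=0$.

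For large $j$ we have $R_{-1}(\Omega_j)\subset\Omega_{j+1}$. On $\{|z|\le4/3\}$ put
\[
E_j=R_j\circ F_j^{-1},\qquad G_j=F_{j+1}\circ R_{-1}\circ F_j^{-1}.
\]
Then $E_j$ is a holomorphic embedding into $M$, $G_j$ is a holomorphic embedding into $\C^n$, $G_j(0)=0$, and $G_j\to A$ uniformly. By Cauchy's estimates there are $0<a<b<1$ such that
\[
a|z|\le|G_j(z)|\le b|z|
\]
on the unit ball $\mathbb B$ for all large $j$. On $\mathbb B$ we have $E_j=E_{j+1}\circ G_j$. Finally, $E_j(\mathbb B)$ contains $R_j(\{|z|\le1/2\})$ for large $j$, so these sets exhaust $M$. Hence $M$ is the direct limit of the balls $\mathbb B$ under the maps $G_j$. By (E), it is biholomorphic to $\C^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} S.~Bera and K.~Verma, \emph{Uniform non-autonomous basins of attraction}, Invent. Math. \textbf{238} (2024).

\bibitem{CT} A.~Chau and L.-F.~Tam, \emph{On the complex structure of K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. \textbf{73} (2006).

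\bibitem{ChT} J.-C.~Chen and H.-H.~Tseng, \emph{Cone theorem via Deligne--Mumford stacks}, Math. Ann. \textbf{345} (2009).

\bibitem{CMS} K.~Cho, Y.~Miyaoka and N.~I.~Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. \textbf{35} (2002).

\bibitem{vC} C.~van Coevering, \emph{Examples of asymptotically conical Ricci-flat K\"ahler manifolds}, Math. Z. \textbf{267} (2011).

\bibitem{De} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{FS} J.~E.~Forn\ae ss and B.~Stens\o nes, \emph{Stable manifolds of holomorphic hyperbolic maps}, Internat. J. Math. \textbf{15} (2004).

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GW} R.~E.~Greene and H.~Wu, \emph{Function theory on manifolds which possess a pole}, Lecture Notes in Math. \textbf{699}, Springer, 1979.

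\bibitem{HT} C.~D.~Hill and M.~Taylor, \emph{Integrability of rough almost complex structures}, J. Geom. Anal. \textbf{13} (2003).

\bibitem{KO} A.~Kasue and T.~Ochiai, \emph{On holomorphic sections with slow growth of Hermitian line bundles on certain K\"ahler manifolds with a pole}, Osaka J. Math. \textbf{18} (1981).

\bibitem{LZ1} C.~Li and Z.~Zhou, \emph{K\"ahler compactification of $\C^n$ and Reeb dynamics}, arXiv:2409.10275.

\bibitem{LZ2} C.~Li and Z.~Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv:2502.11847.

\bibitem{Mc} M.~McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. \textbf{204} (2016).

\bibitem{MSY} N.~Mok, Y.-T.~Siu and S.-T.~Yau, \emph{The Poincar\'e--Lelong equation on complete K\"ahler manifolds}, Compositio Math. \textbf{44} (1981).

\bibitem{Mo} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979).

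\bibitem{Ri} R.~Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. \textbf{175} (1968).

\bibitem{Se} A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967).

\bibitem{Si} N.~Sibony, \emph{A class of hyperbolic manifolds}, Recent developments in several complex variables, Ann. of Math. Stud. \textbf{100}, Princeton Univ. Press, 1981.

\bibitem{SY} Y.-T.~Siu and S.-T.~Yau, \emph{Complete K\"ahler manifolds with nonpositive curvature of faster than quadratic decay}, Ann. of Math. \textbf{105} (1977).

\bibitem{Su} K.~Sugiyama, \emph{On complete K\"ahler manifolds with fast curvature decay}, Osaka J. Math. \textbf{22} (1985), 261--275.

\bibitem{Wa} J.~Wahl, \emph{A cohomological characterization of $\PP^n$}, Invent. Math. \textbf{72} (1983).

\end{thebibliography}

\end{document}
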